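\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\fk}{\mathfrak{k}}
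\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\title[Cohomological smoothness at infinite level]{Cohomological smoothness of $p$-adic Lie towers and of moduli of local shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a $p$-adic Lie group torsor over a smooth rigid analytic variety is cohomologically smooth wherever the image of its geometric Sen morphism lies in no rational hyperplane, and that over a curve this condition is also necessary. The criterion applies to all Shimura varieties. We also prove Howe's cohomological smoothness conjecture for moduli of local shtukas with one leg, for every reductive group and every cocharacter.
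\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a complete algebraically closed extension of $\Q_p$, let $X/C$ be a smooth rigid analytic variety, and let $\pi:\tX\to X$ be a pro-\'etale torsor under a $p$-adic Lie group $K$. Although $\tX$ is a limit of smooth varieties, it need not be cohomologically smooth in the sense of \cite[Definition 23.8]{Scholze}. That property forces every quasi-compact open to have finite dimensional $\F_\ell$-cohomology for $\ell\neq p$, so it can hold only if Betti numbers stay bounded in the tower. It holds for the perfectoid torus. On a component of the infinite level modular curve, it holds near a $C$-point exactly when the associated $p$-divisible group has no extra endomorphisms \cite[Corollary 1.0.2]{IW}.

The main tool for proving cohomological smoothness is the Jacobian criterion of Fargues and Scholze \cite[Theorem IV.4.2]{FS}. It applies to the space of sections of a smooth quasi-projective scheme over the Fargues--Fontaine curve, at the points where the tangent bundle has positive slopes. In \cite{HoweInscription}, Howe attached Banach--Colmez tangent spaces to diamonds that are not given in this form, notably to $p$-adic Lie torsors and to moduli of local shtukas. His transitivity theorem for Schubert cells \cite{HoweTransitivity} was proved with this theory in view. One would like to know that these tangent spaces detect smoothness. We show, for both classes of diamonds, that \emph{connectedness of the tangent spaces implies cohomological smoothness.}

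We begin with towers, and work relative to a smooth morphism $f:X\to Y$ of smooth rigid analytic varieties. Let $\fk=\Lie K$ and $\fk^*=\Hom_{\Q_p}(\fk,\Q_p)$. After trivializing the Tate twist, the geometric Sen morphism of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RCSen} is a map
\[ \theta:\pi^*T_X\longrightarrow \fk\otimes_{\Q_p}\cO_{\tX}. \]
We say that $\lambda\in\fk^*$ is \emph{characteristic} at a point $x$ of $\tX$ if the one-form $\lambda\circ\theta$ vanishes on $T_{X/Y}$ at $x$. We call $x$ \emph{regular} if no nonzero $\lambda$ is characteristic at $x$.

\begin{theorem}\label{thm.towers}
Let $f:X\to Y$ be a smooth morphism of smooth rigid analytic varieties over $C$, and let $\tX\to X$ be a torsor under a $p$-adic Lie group.
\begin{enumerate}
\item The regular points form an open subset $\tX^{\reg}$, and $\tX^{\reg}\to Y$ is cohomologically smooth.
\item If $X$ is a curve and $Y$ is a point, then every cohomologically smooth open subset of $\tX$ is contained in $\tX^{\reg}$.
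\end{enumerate}
\end{theorem}

No de Rham condition, field of definition, or moduli interpretation is assumed, and the proof does not use the Fargues--Scholze criterion.

\begin{remark}
Suppose that $Y$ is a point and $\theta_x$ is injective. In the setting of \cite[Theorem B]{HoweInscription}, the tangent space at $x$ is the space of sections of the bundle $\cE\supseteq\fk\otimes\cO$ on the Fargues--Fontaine curve obtained by allowing a simple pole in the directions $\mathrm{im}\,\theta_x$. The slopes of $\cE$ are non-negative, and the maps $\cE\to\cO$ are exactly the covectors characteristic at $x$. Thus $x$ is regular if and only if its tangent space is connected.
\end{remark}

We turn to local shtukas. Let $E/\Q_p$ be a finite extension, let $G/E$ be a connected reductive group, let $[\mu]$ be a conjugacy class of geometric cocharacters, and let $b\in G(\breve E)$ represent a class in $B(G,[\mu^{-1}])$. Write $\M_{b,[\mu]}$ for the infinite level moduli of modifications $\cE_1\dashrightarrow\cE_b$ of type exactly $[\mu]$, and $\M^\tau_{b,[\mu]}/\Spd\Cp$ for the locus on which the determinant, i.e.\ the push-out to $G/G^{\der}$, takes a fixed value $\tau$. A point is \emph{very special} if the stabilizer of its Hodge--Tate lattice in $G^{\der}(E)$ is not discrete. By \cite[\S2.3]{HoweConjecture}, these points form a closed subset, and they are the points whose tangent space is disconnected. The following is \cite[Conjecture 1.1.4]{HoweConjecture}.

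\begin{theorem}\label{thm.shtukas}
The complement of the very special locus in $\M^\tau_{b,[\mu]}$ is cohomologically smooth over $\Spd\Cp$.
\end{theorem}

This was proved for basic Rapoport--Zink spaces of EL type by Ivanov and Weinstein \cite{IW}, and for all Rapoport--Zink spaces of EL type by Howe \cite{HoweConjecture}. When $[\mu]$ is not minuscule, $\M^\tau_{b,[\mu]}$ is a torsor over an open in a Schubert cell that is not a rigid analytic variety, so Theorem \ref{thm.towers} does not apply. We follow instead the strategy of \cite{IW, HoweConjecture}, and realize $\M^\tau_{b,[\mu]}$ as a space of sections. The scheme that we use is modeled on a degeneration of $G$ studied by Drinfeld and Gaitsgory \cite[\S2.4]{DG}, and its sections are identified using \cite{HoweTransitivity}.

Theorem \ref{thm.towers} comes from a finer statement that treats one covector at a time. Fix a lattice $L\subset\fk$ with $[L,L]\subseteq p^2L$, small enough that the groups $K_a=\exp(p^aL)$, $a\geq0$, are open subgroups of $K$, and let $L^*\subset\fk^*$ be the dual lattice. Fix also $\Lambda=\overline{\F}_\ell$ and an injective character $\psi:\Q_p/\Z_p\to\Lambda^\times$. For $\lambda\in L^*$ and $a\leq m\leq 2a$, the formula
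\[ \chi_{m,\lambda}(\exp w)=\psi\big(p^{-m}\lambda(w)\big) \]
defines a character of $K_a/K_m$.

\begin{theorem}\label{thm.wavefront}
Suppose that $K$ is compact, $X$ is quasi-compact, and $Y$ is a point. If $\lambda\in L^*$ is characteristic at no point of $\tX$, then there is an $M$ such that, for all $a\gg0$, the character $\chi_{a+M,\lambda}$ of $K_a$ occurs in none of the representations $H^i_c(\tX,\Lambda)$ and $H^i(\tX,\Lambda)$.
\end{theorem}

In other words, the wave front sets of these representations consist of characteristic covectors. The proof adapts to sheaves the principle of non-stationary phase for $p$-adic oscillatory integrals (see \cite{Heifetz}). The role of the additive character is played by the Kummer sheaves of exponentials, which are the kernels of Ramero's Fourier transform \cite{Ramero} (see also \cite{ALB}). The main step is to show that, on small discs, an arbitrary tower is approximated by such a Kummer tower, with linear phase given by $\theta$.

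\begin{example}
Suppose that $K$ is compact and that $X$ is projective with nonzero Euler characteristic. A rank one local system on $\tX/K_a$ has the same Euler characteristic as $\tX/K_a$, so every character $\chi_{m,\lambda}$ occurs in the cohomology of $\tX$. Theorem \ref{thm.wavefront} then shows that each of the one-forms $\lambda\circ\theta$ has a zero. This is a Poincar\'e--Hopf theorem for towers.
\end{example}

\subsection{An application}

Let $(\mathsf G,\mathsf X)$ be any Shimura datum, and let $\widetilde S$ be a connected component of the associated Shimura variety over $\Cp$ with neat level away from $p$ and infinite level at $p$. Write $\pi_{\mathrm{HT}}$ for its Hodge--Tate period map.

\begin{corollary}
The set of $x\in\widetilde S$ such that $\pi_{\mathrm{HT}}(x)$ has discrete stabilizer in $\mathsf G^{\der}(\Q_p)$ is open and cohomologically smooth. If $\widetilde S$ has dimension one, it is the largest cohomologically smooth open subset.
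\end{corollary}
\begin{proof}
The space $\widetilde S$ is a torsor over a component at finite level, under the closure of an arithmetic group. By strong approximation, this closure has Lie algebra $\fg^{\der}=\Lie\mathsf G^{\der}(\Q_p)$. By \cite[Theorem 1.1.4]{RCShimura}, the image of $\theta_x$ is the nilradical of the parabolic subalgebra $\mathfrak p_x$ fixing $\pi_{\mathrm{HT}}(x)$. The Killing form therefore identifies the covectors characteristic at $x$ with $\fg^{\der}\cap\mathfrak p_x$, which is the Lie algebra of the stabilizer. Now apply Theorem \ref{thm.towers}.
\end{proof}

For the modular curve this recovers \cite[Corollary 1.0.2]{IW}. Our proof of necessity is special to curves, and we leave the following open.

\begin{question}
Does Theorem \ref{thm.towers}-(2) hold when $\dim X>1$?
\end{question}

\subsection{Outline}
In \S\ref{s.prelim} we collect facts about discs and compare the geometric Sen morphism with Kummer theory. In \S\ref{s.towers} we prove Theorems \ref{thm.wavefront} and \ref{thm.towers}. In \S\ref{s.shtukas}, which is independent of \S\ref{s.prelim} and \S\ref{s.towers}, we prove Theorem \ref{thm.shtukas}.

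\section{Preliminaries}\label{s.prelim}

\subsection{Conventions}
Rigid analytic varieties are separated. We view them as diamonds, which does not change their \'etale sites \cite[Lemma 15.6]{Scholze}. We write $C'$ for a complete algebraically closed extension of $C$, and a $C'$-point means a map from $\Spa(C',\cO_{C'})$. We fix an isomorphism $\Z_p(1)\cong\Z_p$.

We use the six functors of \cite{Scholze}, in particular base change and the projection formula for $Rf_!$. We also use that quasi-compact quasi-separated (qcqs) \'etale spaces over a cofiltered limit of spatial diamonds, and maps between them, descend to a finite stage, and that the cohomology of a bounded below complex takes such a limit to a colimit \cite[Propositions 11.23 and 14.9]{Scholze}.

Torsors are right torsors. We put $X_a=\tX/K_a$. For a space $U$ over $X_n$ and $a\geq n$, we write $U_a$ and $\tU$ for its pullbacks to $X_a$ and $\tX$. For $a\leq m\leq 2a$, the logarithm is a group isomorphism $K_a/K_m\cong p^aL/p^mL$. Hence, for $\lambda\in L^*$ and $s\leq a$, there is a homomorphism
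\[ K_a\to\Z/p^s,\qquad \exp w\mapsto p^{-a}\lambda(w). \]
For a $K_a$-torsor $\cT\to Z$, we write $\eta^s_{a,\lambda}(\cT)\in H^1(Z,\Z/p^s)$ for the class of its push-out. The quotient $\cT/K_{a+s}$ is a trivial torsor if and only if these classes vanish for all $\lambda$.

\subsection{Actions of discs}
Let $\D=\Spa C\langle v\rangle$ be the closed unit disc, viewed as an additive group, and let $\D_a=p^a\D$. We write actions of these groups as $(z,v)\mapsto z+v$.

\begin{lemma}\label{lemma.lifting}
Let $Z$ be a spatial diamond over $C$ with an action of $\D_a$, and let $U\to Z$ be qcqs, separated and \'etale.
\begin{enumerate}
\item The action has at most one lift to $U$. The action of $\D_{a'}$ lifts for $a'\gg0$.
\item If $U\to Z$ is finite \'etale and splits after pullback along the orbit map $\D_{a,C'}\to Z$ of every $C'$-point, then the action of $\D_a$ lifts.
\end{enumerate}
\end{lemma}
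\begin{proof}
Let $T$ be a spatial diamond. Two sections of a separated \'etale map to $T\times\D_a$ agree on an open and closed subset. If they agree on $T\times\{0\}$, this subset contains the fibers over all $C'$-points of $T$, as these are connected. It then contains all points of rank one, so it is everything.

Now pull back $U\to Z$ along the composite $U\times\D_a\to Z\times\D_a\to Z$. The result has a tautological section over $U\times\{0\}$, and a lift of the action is an extension of this section. By the first paragraph, there is at most one extension, and, taking $T=U\times\D_a$, any extension is an action. Since $U\times\{0\}=\varprojlim U\times\D_{a'}$, we obtain (1).

For (2), uniqueness and descent reduce us to extending the section over $T\times\D_a$ for a strictly totally disconnected $T\to U$. It extends over each connected component $\Spa(C',C'^+)$ of $T$ by hypothesis, because finite \'etale covers of the disc do not depend on $C'^+$. This extension spreads out to an open and closed neighborhood of the component, and the results glue by uniqueness.
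\end{proof}

\subsection{Kummer classes}
A unit $F$ on $Z$ has a Kummer class $[F]\in H^1(Z,\Z/p^s)$. For $h\in p^2\cO^+(Z)$ we put $\kappa(h)=[\exp h]$. This is additive in $h$ and vanishes for $h\in p^{s+2}\cO^+(Z)$. For a constant $\beta\in p^2\cO_C$,
\begin{equation}\label{eq.nontrivial}
\kappa(\beta v)\neq0\ \text{ in } H^1(\D,\Z/p^s)\quad\text{if } |\beta|\geq|p|^s,
\end{equation}
because the series $\exp(p^{-s}\beta v)$ does not converge on $\D$.

\begin{lemma}\label{lemma.character-sum}
Let $M\geq2$, let $Z$ be a spatial diamond over $C$, and let $q:Z\times\D\to Z$ be the projection. For $\beta\in p^2\cO^+(Z)$, let $\cK_\beta$ be the rank one $\Lambda$-local system on $Z\times\D$ attached to $\kappa(\beta v)$ and a faithful character of $\Z/p^M$. If $p^M\in\beta\cO^+(Z)$, then $Rq_!\cK_\beta=0$.
\end{lemma}
\begin{proof}
Put $N=Rq_!\cK_\beta$. On $Z\times\D\times\D$, the pullback of $\cK_\beta$ along the addition map is $\cK_\beta\boxtimes\cK_\beta$. Applying $!$-pushforward along the last factor gives
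\[ q^*N\cong q^*N\otimes\cK_\beta. \]
Suppose first that $Z=\Spd C$ and $\beta=p^M$. Then $q^*N$ has constant cohomology sheaves and $\cK_{p^M}$ is nontrivial by \eqref{eq.nontrivial}, so $N=0$. In general, write $p^M=\beta\beta'$ and pull back the displayed isomorphism along $v\mapsto\beta'v$. We obtain $q^*N\cong q^*N\otimes\cK_{p^M}$. Apply $Rq_!$. The left side becomes $N(-1)[-2]$, and the right side becomes zero by the first case.
\end{proof}

\subsection{The geometric Sen morphism}
We recall what we need from \cite[Theorems 3.3.2 and 3.3.4]{RCSen}. The map $\theta$ is $\cO$-linear and equivariant for the adjoint action of $K$. It is compatible with pullback along maps of smooth varieties and with homomorphisms of structure groups. Its construction in toric charts shows that it is also compatible with extension of $C$.

On $\T=\Spa R$, $R=C\langle z^{\pm1}\rangle$, the construction is as follows. Let $\T_\infty=\Spa R_\infty$ be the perfectoid torus, and let $\gamma$ be the chosen generator of its Galois group. Let $\cT\to\T$ be a torsor under a compact $p$-adic Lie group with a representation $\rho$ on $\Q_p^N$, and put $\cT_\infty=\cT\times_\T\T_\infty$. Suppose that $P\in\GL_N(\cO(\cT_\infty))$ satisfies
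\begin{equation}\label{eq.sen-matrix}
P(tk)=\rho(k)^{-1}P(t),\qquad \gamma(P)=PA,\qquad A\in\GL_N(R),
\end{equation}
with $A$ unipotent or congruent to $1$ modulo $p^2$. Then
\begin{equation}\label{eq.sen-formula}
d\rho\big(\theta(z\partial_z)\big)=\epsilon\,P\log(A)P^{-1}
\end{equation}
for a universal sign $\epsilon$. We choose the sign so that $\theta(z\partial_z)=1$ for $\cT=\T_\infty$. By functoriality, the $\Z_p$-torsor of $p$-power roots of a function $F$ with $|F|=1$ has $\theta=d\log F$.

\begin{lemma}\label{lemma.sen-kummer}
There is an integer $c\geq1$, depending only on $L$, with the following property. Let $a\geq c$, let $\cT$ be a $K_a$-torsor on $\D_{C'}$, let $\lambda\in L^*$, and let $F$ be a unit on $\D_{C'}$ with $F(0)=1$ and $[F]=\eta^a_{a,\lambda}(\cT)$. Then, everywhere on $\cT$,
\[ \big|\,p^{-a}\lambda(\theta(\partial_v))-F'/F\,\big|\leq|p|^{a-c}. \]
\end{lemma}
\begin{proof}
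We may assume $C'=C$. The disc is covered by the two tori $v=z$ and $v=z-1$, so it suffices to prove the same estimate on $\T$, with $z\partial_z$ in place of $\partial_v$. By Ado's theorem, for $a$ large there is a representation $\rho:K_a\to\GL_N(\Z_p)$ obtained by exponentiating a fixed faithful representation $d\rho$ of $\fk$. We write $O(p^r)$ for a term of norm at most $|p|^r$ times a constant depending only on $L$ and $d\rho$.

We use two standard facts.
\begin{enumerate}
\item[(i)] If $\mathcal P\to\T_\infty$ is a torsor under a profinite group $H$, then the higher continuous cohomology of $H$ with values in $\cO^+(\mathcal P)$ is almost zero. In particular, a function on $\mathcal P$ that is $H$-invariant up to $O(p^r)$ lies in $R_\infty+O(p^r)$.
\item[(ii)] There is a $\gamma$-stable orthogonal decomposition $R_\infty=R\oplus R'$, and $\gamma-1$ has an inverse on $R'$ of norm at most $|p|^{-1}$.
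\end{enumerate}
Since $\rho=1+O(p^a)$, the successive approximations of the Tate--Sen method \cite[\S3.2]{BC} produce from (i) and (ii) a solution of \eqref{eq.sen-matrix} with $P=1+O(p^a)$ and $A=1+O(p^a)$.

Choose a linear form $\tilde\lambda$ on $N\times N$ matrices with $\tilde\lambda\circ d\rho=\lambda$ and with norm bounded independently of $\lambda$. Put
\[ W_1=p^{-a}\tilde\lambda(P-1),\qquad \alpha_1=p^{-a}\tilde\lambda(A-1)\in R. \]
By \eqref{eq.sen-matrix} and \eqref{eq.sen-formula}, the following hold up to $O(p^a)$:
\[ W_1(tk)=W_1(t)-p^{-a}\lambda(\log k),\qquad (\gamma-1)W_1=\alpha_1,\qquad p^{-a}\lambda(\theta(z\partial_z))=\epsilon\alpha_1. \]

Let $\cT'$ be the $\Z_p$-torsor of $p$-power roots of $F$. By (i), there is a function $W_2$ on $\cT'_\infty$ with $W_2(t+n)=W_2(t)-n$ for $n\in\Z_p$. By (ii), we can arrange that $\alpha_2=(\gamma-1)W_2$ lies in $R$. The matrix $\left(\begin{smallmatrix}1&W_2\\0&1\end{smallmatrix}\right)$ solves \eqref{eq.sen-matrix} for the standard unipotent representation of $\Z_p$, so $\epsilon\alpha_2=z\partial_zF/F$.

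By hypothesis, $\cT$ and $\cT'$ have isomorphic push-outs to $\Z/p^a$. Let $\mathcal P$ be the fiber product of $\cT_\infty$ and $\cT'_\infty$ over this common quotient. It is a torsor over $\T_\infty$ under $K_a\times_{\Z/p^a}\Z_p$, with a commuting action of $\gamma$, and $W_1-W_2$ is invariant up to $O(p^a)$. By (i), $W_1-W_2=W+O(p^a)$ with $W\in R_\infty$. Therefore
\[ \alpha_1-\alpha_2=(\gamma-1)W+O(p^a) \]
in $R_\infty$. The projection to $R$ has norm one and kills $(\gamma-1)W$. Hence $\alpha_1-\alpha_2=O(p^a)$, which is the claim.
\end{proof}

A unit $F$ as in the lemma always exists, because $\D_{C'}$ has trivial Picard group.

\begin{lemma}\label{lemma.one-step}
Let $a$, $\cT$ and $\lambda$ be as in Lemma \ref{lemma.sen-kummer}. Let $t\in\cT(C')$ lie above $0$, and put $\beta=p^{-a}\lambda(\theta_t(\partial_v))$. Then $|\beta|\leq1$ and, for $j\geq2$ and $s\leq\min(2j-3,\,a-c)$,
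\[ \eta^s_{a,\lambda}(\cT)=\kappa(\beta v)\quad\text{in } H^1(\D_{j,C'},\Z/p^s). \]
\end{lemma}
\begin{proof}
Write $F=1+\sum_{i\geq1}F_iv^i$. As $F$ is a unit, $|F_i|<1$. By Lemma \ref{lemma.sen-kummer}, $|\beta-F_1|\leq|p|^{a-c}$. On $\D_j$ we have $F-1\in p^j\cO^+$, so $F=\exp(\log F)$ and $\log F-F_1v\in p^{2j-1}\cO^+$. It follows that $\log F-\beta v\in p^{s+2}\cO^+$.
\end{proof}

\section{Proof of the results on towers}\label{s.towers}

We first linearize the tower along the flow of a vector field (\S\ref{ss.linearization}). Averaging along this flow gives Theorem \ref{thm.wavefront} in families (\S\ref{ss.vanishing}), and Theorem \ref{thm.towers}-(1) follows by compactness (\S\ref{ss.smoothness}). The converse for curves is proved in \S\ref{ss.curves}.

\subsection{Linearization}\label{ss.linearization}

Let $V$ be a quasi-compact smooth rigid analytic variety with an action of $\D$, and let $\partial$ be the vector field that generates the action. Let $\tV\to V$ be a $K_n$-torsor, and put $V_a=\tV/K_a$ and $\Theta=\theta(\partial)\in\fk\otimes\cO(\tV)$. To \emph{rescale} the action means to compose it with multiplication by a power of $p$. This multiplies $\partial$ and $\Theta$ by the same power.

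\begin{proposition}\label{prop.linearization}
After rescaling the action, the following hold.
\begin{enumerate}
\item $\Theta\in p^2L\otimes\cO^+(\tV)$.
\item For all $a\gg0$, the action of $\D_a$ lifts to $V_a$. For $x\in\tV(C')$ with image $x_a$ in $V_a$, we write
\[ o_{x,a}:\D_{C'}\to V_a,\qquad u\mapsto x_a+p^au. \]
\item For every $M\geq1$ there is an $a(M)$ such that, for all $a\geq a(M)$, all $C'$, all $x\in\tV(C')$ and all $\lambda\in L^*$,
\[ \eta^M_{a,\lambda}(o_{x,a}^*\tV)=\kappa\big(\lambda(\Theta_x)u\big)\quad\text{in } H^1(\D_{C'},\Z/p^M). \]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $a_0=\max(n,c+3)$. Using quasi-compactness and Lemma \ref{lemma.lifting}-(1), we rescale so that (1) holds and so that the action of all of $\D$ lifts to $V_{a_0}$, $V_{a_0+1}$ and $V_{a_0+2}$.

Suppose that $a\geq a_0$ and that the action of $\D_a$ lifts to $V_a$. The map $o_{x,a}$ sends $\partial_u$ to $p^a\partial$. Hence Lemma \ref{lemma.one-step} applies to $o_{x,a}^*\tV$ with $\beta=\lambda(\Theta_x)$, and gives
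\begin{equation}\label{eq.step}
\eta^s_{a,\lambda}(o_{x,a}^*\tV)=\kappa\big(\lambda(\Theta_x)u\big)\ \text{ on }\D_{j,C'},\qquad s\leq\min(2j-3,\,a-c).
\end{equation}
Take $j=s=3$. By (1), $\lambda(\Theta_x)u\in p^5\cO^+$ on $\D_3$, so the right side vanishes. As $\lambda$ is arbitrary, $V_{a+3}\to V_a$ splits over every orbit of $\D_{a+3}$. By Lemma \ref{lemma.lifting}-(2), the action of $\D_{a+3}$ lifts to $V_{a+3}$. This proves (2) for all $a\geq a_0$, by induction.

For (3), let $j=M+3$ and $s=M+j=2j-3$, and suppose that $a-j\geq\max(a_0,s+c)$. Apply \eqref{eq.step} at level $a-j$, and identify $\D$ with $\D_j$ by multiplication by $p^j$. The restriction of $o_{x,a-j}$ to $\D_j$ is then the composite of $o_{x,a}$ with $V_a\to V_{a-j}$. So the two sides of \eqref{eq.step} are the images of the two sides of (3) under
\[ H^1(\D_{C'},\Z/p^M)\xrightarrow{\;p^j\;}H^1(\D_{C'},\Z/p^{M+j}). \]
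This map is injective because $\D_{C'}$ is connected.
\end{proof}

\subsection{Non-stationary phase}\label{ss.vanishing}

The map $X_0\to X$ is \'etale, and it is finite when $K$ is compact. Replacing $X$ with $X_0$, we may assume $K=K_0$ in the proofs of Theorems \ref{thm.wavefront} and \ref{thm.towers}.

For $M\leq a$, let $\cL^M_{a,\lambda}$ be the eigensheaf for $\chi_{a+M,\lambda}$ in the pushforward of $\Lambda$ along $X_{a+M}\to X_a$. It is the rank one local system attached to $\eta^M_{a,\lambda}(\tX)$ and a faithful character of $\Z/p^M$.

\begin{theorem}\label{thm.vanishing}
Suppose that $X$ is quasi-compact and that $\lambda\in L^*$ is characteristic at no point of $\tX$. Then every sufficiently large $M$ has the following property. Let $B$ be a spatial diamond over $Y$, let $U\to X_n\times_YB$ be qcqs, separated and \'etale for some $n$, and write $g_a:U_a\to B$ for the projections. Then
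\[ Rg_{a,!}\cL^M_{a,\lambda}=0\quad\text{for all } a\gg0. \]
\end{theorem}
\begin{proof}
We first localize. Let $x$ be a point of $\tX$. Near $\pi(x)$, the variety $X$ is \'etale over $\D^d\times Y'$ for an affinoid open $Y'\subseteq Y$. For one of the $d$ coordinate vector fields $\partial$, the function $\lambda(\theta(\partial))$ does not vanish at $x$. It is therefore invertible on the preimage $\tV\ni x$ of a quasi-compact open $V$ in some $X_{n'}$. By Lemma \ref{lemma.lifting}, translation in this coordinate lifts, after rescaling, to an action of $\D$ on $V$ over $Y$.

Finitely many such $\tV$ cover $\tX$, and they do not depend on $U$. We can increase $n$ and $n'$ by pulling back. By Mayer--Vietoris, it thus suffices to treat one such $V$, together with the spaces $U$ that are qcqs, separated and \'etale over some $V_n\times_YB$.

Rescale the action as in Proposition \ref{prop.linearization}. The function $\beta=\lambda(\Theta)\in p^2\cO^+(\tV)$ is invertible and $\tV$ is quasi-compact. Hence $p^M\in\beta\cO^+(\tV)$ for every sufficiently large $M$. Fix such an $M\geq2$, take $a\gg0$, and write $\cL=\cL^M_{a,\lambda}$. Let
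\[ q,\ \act:V_a\times\D\to V_a,\qquad q(y,u)=y,\quad\act(y,u)=y+p^au. \]
We claim that
\begin{equation}\label{eq.orbit-vanishing}
Rq_!\,\act^*\cL=0.
\end{equation}
By base change, this can be checked at each geometric point $\Spa(C',C'^+)\to V_a$. Lift the point to a point $x$ of $\tV$. Finite \'etale covers of the disc do not depend on $C'^+$, so Proposition \ref{prop.linearization}-(3) identifies the restriction of $\act^*\cL$ to $\Spa(C',C'^+)\times\D$ with $\cK_{\beta(x)}$. The claim now follows from Lemma \ref{lemma.character-sum}.

By Lemma \ref{lemma.lifting}, for $a\gg0$ the group $\D_a$ acts on $U$ over $B$, compatibly with its action on $V_n$. It then acts on $U_a=U\times_{V_n}V_a$, and \eqref{eq.orbit-vanishing} holds on $U_a$ by base change. On $U_a\times\D$ we have $g_a\circ q=g_a\circ\act$, and $\act$ is the composite of $q$ with an automorphism. Therefore
\[ 0=Rg_{a,!}Rq_!\,\act^*\cL=Rg_{a,!}R\act_!\,\act^*\cL=Rg_{a,!}\cL(-1)[-2].\qedhere \]
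\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.wavefront}]
The groups $K_a$ are pro-$p$ and $\ell\neq p$. So the eigenspaces for $\chi_{a+M,\lambda}$ in $H^i_c(\tX,\Lambda)$ and $H^i(\tX,\Lambda)$ are $H^i_c(X_a,\cL^M_{a,\lambda})$ and $H^i(X_a,\cL^M_{a,\lambda})$. The first vanishes by Theorem \ref{thm.vanishing}. The second vanishes by Poincar\'e duality on $X_a$ and Theorem \ref{thm.vanishing} for $-\lambda$.
\end{proof}

\subsection{Cohomological smoothness}\label{ss.smoothness}

\begin{proof}[Proof of Theorem \ref{thm.towers}-(1)]
Let $S=L^*\setminus pL^*$, a profinite set. The pairs $(x,\lambda)\in|\tX|\times S$ with $\lambda$ characteristic at $x$ form the zero locus of a section of a vector bundle on $\tX\times\underline S$. This locus is closed and $S$ is compact, so $\tX^{\reg}$ is open. It is stable under $K$ by the equivariance of $\theta$, so it is the preimage of an open subset of $X$. Cohomological smoothness is local on the source. We may therefore assume that $X$ is affinoid, that $f$ has relative dimension $d$, and that $\tX=\tX^{\reg}$.

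\emph{Step 1: stabilization.} Let $U$ and $B$ be as in Theorem \ref{thm.vanishing}. We claim that
\begin{equation}\label{eq.stable}
Rg_{m-1,!}\F_\ell\to Rg_{m,!}\F_\ell\ \text{ is an isomorphism for } m\gg0.
\end{equation}
We may extend scalars to $\Lambda$. Theorem \ref{thm.vanishing} provides an integer $M(\lambda)$ for each $\lambda\in S$. Choose $\lambda_1,\dots,\lambda_r\in S$ such that the sets $\lambda_i+p^{M_i}L^*$ cover $S$, where $M_i=M(\lambda_i)$, and let $M=\max M_i$.

For $m\geq 2M$, the abelian group $K_{m-M}/K_m$ acts on $Rg_{m,!}\Lambda$. The complement of the summand $Rg_{m-1,!}\Lambda$ is the sum of the eigen-summands for the characters $\chi_{m,\lambda}$ with $\lambda\in S$. Each of these characters agrees with some $\chi_{m,\lambda_i}$ on $K_{m-M_i}$. Its eigen-summand is thus a summand of $Rg_{m-M_i,!}\cL^{M_i}_{m-M_i,\lambda_i}$, which vanishes for $m\gg0$. This proves \eqref{eq.stable}.

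\emph{Step 2: duality.} The map $\pi$ is proper and pro-\'etale, so $f\circ\pi$ is compactifiable of finite transcendence dimension. Let $B\to Y$ be strictly totally disconnected, and keep the names $f$ and $\pi$ for the base changes to $B$. For a complex $A\in D_{\text{\'et}}(B,\F_\ell)$, put
\[ \mathcal F=Rf^!A=f^*A(d)[2d]. \]
By the definition of cohomological smoothness, it suffices to give an isomorphism $\pi^*\mathcal F\cong R\pi^!\mathcal F$ that is natural in $A$.

We use the Haar measure, as in \cite[Proposition 24.2]{Scholze}. Writing $\pi_m:X_m\to X$, we have $R\pi_!\pi^*\mathcal F=\varinjlim\pi_{m*}\pi_m^*\mathcal F$. The normalized traces $[K_0:K_m]^{-1}\mathrm{tr}_{\pi_m}$ define a map from this object to $\mathcal F$. Its adjoint is a map
\[ h:\pi^*\mathcal F\to R\pi^!\mathcal F. \]
The categories $D_{\text{\'et}}$ are left complete, so both sides commute with the Postnikov limit $A=R\varprojlim\tau^{\geq-i}A$. We may therefore assume that $A$ is bounded below. It then suffices to show that $h$ is an isomorphism on sections over every qcqs separated \'etale space over $\tX\times_YB$. Each of these has the form $\tU$ with $U$ as above.

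We have $R\Gamma(U_m,\mathcal F)=R\!\Hom(Rg_{m,!}\F_\ell,A)$. By \eqref{eq.stable}, the trace maps between these complexes are isomorphisms for $m\gg0$. So are the pullback maps, since the composite of pullback and trace is multiplication by a power of $p$. Finally,
\begin{align*}
R\Gamma(\tU,\pi^*\mathcal F)&=\varinjlim_{\text{pullback}}R\Gamma(U_m,\mathcal F),\\
R\Gamma(\tU,R\pi^!\mathcal F)&=R\!\Hom\big(\varinjlim Rg_{m,!}\F_\ell,A\big)=R\varprojlim_{\text{trace}}R\Gamma(U_m,\mathcal F).
\end{align*}
For $m\gg0$ both are identified with $R\Gamma(U_m,\mathcal F)$, and $h$ becomes multiplication by $[K_0:K_m]^{-1}$.
\end{proof}

\subsection{The case of curves}\label{ss.curves}

\begin{proof}[Proof of Theorem \ref{thm.towers}-(2)]
Suppose that some nonzero $\lambda\in L^*$ is characteristic at a point $x$ of a cohomologically smooth open subset. After passing to the rank one generalization of $x$ and enlarging $C$, we may assume that $x$ is a $C$-point. Replace $X$ with a small closed disc around the image of $x$ in some $X_n$, and $K$ with $K_n$. Then $X=\D$, the point $x$ lies above $0$, and $\tX$ is cohomologically smooth. In particular, every quasi-compact open in $\tX$ has finite dimensional $\F_\ell$-cohomology \cite[Proposition 23.12]{Scholze}.

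\emph{Step 1: reduction to a tower of discs.} For an $\F_\ell$-local system $\mathcal F$ on $\D$ and $j\geq1$, the restriction $H^1(\D,\mathcal F)\to H^1(\D_j,\mathcal F)$ is surjective. Indeed, by Poincar\'e duality it suffices to see that $H^0_c(\D\setminus\D_j,\mathcal F^\vee)=0$. This holds because the closed subset $\D\setminus\D_j$ is connected and is not proper over $C$.

Applying this at each level of the tower shows that $H^1(\tX,\F_\ell)$ surjects onto $H^1(\pi^{-1}\D_j,\F_\ell)$. The source is finite dimensional. The colimit over $j$ of the targets is the $H^1$ of the profinite set $\pi^{-1}(0)$, which is zero. Hence $H^1(\pi^{-1}\D_j,\F_\ell)=0$ for some $j$. Moreover, $\pi^{-1}\D_j$ has finitely many connected components.

Increase $n$, and replace $\tX$ with the component containing $x$. Then each $X_m$ with $m\geq n$ is a connected smooth affinoid curve with $H^1(X_m,\F_\ell)=0$, since this group is a summand of $H^1(\tX,\F_\ell)$. Such a curve is a closed disc. Indeed, by \cite[Theorem 1.1]{vdP} it is the complement of $e\geq1$ disjoint open discs in a smooth projective curve of some genus $g$, and its $H^1$ has dimension $2g+e-1$. We rename $X=X_n$.

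\emph{Step 2: $\lambda$ is characteristic at every $C$-point.} Choose coordinates $v$ on $X$ and $w$ on $X_m$ that identify both with $\D$. For $k\neq1$ in $K_n/K_m$, the function $k^*w-w$ has no zero, so it has a constant absolute value $\delta_k$. Put $\delta_1=0$. For a $C$-point $w_0$ of $X_m$, the function $v-v(w_0)$ is a unit times $\prod_k(w-w_0k)$. Comparing supremum norms shows that this unit has absolute value one.

It follows that the closed disc of radius $\delta$ around $w_0$ is a connected component of the preimage of the closed disc of radius $\prod_k\max(\delta,\delta_k)$ around $v(w_0)$. Its stabilizer is $\{k:\delta_k\leq\delta\}$. Neither expression involves $w_0$. Letting $m$ vary, we conclude that the monodromy group of $\tX$ over a closed disc in $X$, viewed as a subgroup of $K_n$, depends only on the radius of the disc.

Now apply Proposition \ref{prop.linearization} to the translation action on $X=\D$. By the previous paragraph, the vanishing of $\eta^M_{a,\lambda}(o_{y,a}^*\tX)$ does not depend on $y\in\tX(C)$. For $a\geq a(M)$ this class equals $\kappa(\lambda(\Theta_y)u)$, which vanishes for $y=x$. By \eqref{eq.nontrivial}, $|\lambda(\Theta_y)|<|p|^M$ for all $y$ and all $M$. Thus $\lambda(\Theta_y)=0$.

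\emph{Step 3: a contradiction.} Let $\mathfrak h\subseteq\fk$ be the smallest subspace with $\Theta_y\in\mathfrak h\otimes C$ for all $y\in\tX(C)$. It is proper by Step 2. It is stable under $K_n$, so it is an ideal. The quotient of $\tX$ by $\exp(p^nL\cap\mathfrak h)$ is a torsor $\cT$ under a group $K'_n=\exp(p^nL')$ of positive dimension, where $L'$ is the image of $L$ in $\fk/\mathfrak h$. Its Sen morphism vanishes at all $C$-points. Let $c$ be the constant of Lemma \ref{lemma.sen-kummer} for $L'$.

Fix $a\geq\max(n,c+3)$. Then $\cT/K'_a$ has a section over some closed disc of radius $r_a$ around $0$. Identify this disc with $\D$, and let $F$ be the unit attached by Lemma \ref{lemma.sen-kummer} to the resulting $K'_a$-torsor and a covector in $(L')^*$. The lemma gives $\|F'/F\|\leq|p|^{a-c}$. So the formal series $\log F=\sum f_iv^i$ satisfies $|f_i|\leq|p|^{a-c}/|i|$.

Put $t=a-c-3$. For every $i\geq1$ we have $\mathrm{ord}_p(i)\leq t+ip^{-t}$. Hence $\log F\in p^3\cO^+$ on the disc of radius $|p|^{p^{-t}}$, and $F$ is a $p$th power there. As the covector is arbitrary, $\cT/K'_{a+1}$ has a section over the disc of radius
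\[ r_{a+1}=r_a\,|p|^{p^{c+3-a}}. \]
Iterating, we obtain radii that decrease to a positive limit. Therefore all the covers $\cT/K'_a$ split over a single disc $\D_j$. Then $\pi^{-1}\D_j$ has infinitely many connected components, which is a contradiction.
\end{proof}

\section{Proof of the result on local shtukas}\label{s.shtukas}

\subsection{The moduli problem}
For an affinoid perfectoid $\Spa(R,R^+)$ over $\Cp$, let $\FF_R$ be the algebraic Fargues--Fontaine curve for $E$. It has a canonical divisor $\infty=\Spec R$, with completion $\Spec\B^+_\dR(R)$. We abbreviate
\[ \FF=\FF_{\Cp},\qquad \B^+=\B^+_\dR(\Cp),\qquad \B=\B^+[1/\xi], \]
where $\xi$ is a uniformizer of $\B^+$. The ring $\B^+$ is strictly henselian and contains $\overline E$, so we may choose a representative $\mu$ of $[\mu]$ and a trivialization of $\cE_b$ over $\B^+$. Write $\det:G\to G/G^{\der}$ for the quotient map.

An $(R,R^+)$-point of $\M^\tau_{b,[\mu]}$ is an isomorphism $\alpha:\cE_1\to\cE_b$ over $\FF_R\setminus\infty$ such that $\det\alpha=\tau$ and such that the induced element of $G(\B_\dR(R))$ lies in $G(\B^+_\dR)\xi^\mu G(\B^+_\dR)$ at every geometric point. (Nothing below depends on the sign convention for $\mu$.) Since $\det$ is surjective on $\B^+$-points, we can change the trivialization so that $\tau=\det\xi^\mu$ over $\B$.

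Let $Z^\circ\to\FF\setminus\infty$ be the scheme of isomorphisms $\cE_1\to\cE_b$ with determinant $\tau$. It is a $G^{\der}$-torsor, and $Z^\circ_\B=G^{\der}_\B\,\xi^\mu$. The smooth group
\[ J=\{(g_1,g_2)\in G\times G:\det g_1=\det g_2\} \]
acts transitively on $Z^\circ_\B$ by $g\mapsto g_1gg_2^{-1}$.

\subsection{A smooth model of the double coset}
The following proposition extends $Z^\circ$ across $\infty$. It is a version over $\FF$ of the homogeneous space of \cite[Proposition 2.4.4]{DG}, which is related there to the Vinberg semigroup. We give a direct construction.

\begin{proposition}\label{prop.model}
There is a smooth quasi-projective scheme $Z\to\FF$, open in a scheme $\overline Z$ affine over $\FF$, such that:
\begin{enumerate}
\item $Z$ and $\overline Z$ both restrict to $Z^\circ$ over $\FF\setminus\infty$;
\item the action of $J$ extends to $Z_{\B^+}$, and $\xi^\mu$ extends to a point $z_0\in Z(\B^+)$;
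\item the orbit map $o:J_{\B^+}\to Z_{\B^+}$ of $z_0$ is smooth and surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a closed embedding $G\subseteq\mathrm{SL}(V)$, and let $n=\dim V$. Let $k_1\leq\dots\leq k_n$ be the weights of $\mu$ on $V$, and put $w_j=k_1+\dots+k_j$. Consider the vector bundle
\[ \mathcal W=\bigoplus_{j=1}^n\mathcal{H}om\Big(\textstyle\bigwedge^j\cE_1(V),\bigwedge^j\cE_b(V)\Big)(-w_j\infty). \]
The map $\alpha\mapsto(\bigwedge^j\alpha)_j$ is a closed immersion of $Z^\circ$ into $\mathcal W|_{\FF\setminus\infty}$, because $G$ is closed in $\mathrm{End}(V)$. Let $\overline Z$ be the normalization of the closure of $Z^\circ$ in $\mathcal W$.

The scheme $\FF$ is covered by spectra of Dedekind rings of characteristic zero, so it is excellent. Thus $\overline Z$ is finite over $\mathcal W$, and its formation commutes with base change to $\B^+$ \cite[\S6.14]{EGA}. The group $J$ acts linearly on $\mathcal W_{\B^+}$. Since it is smooth, it also acts on $\overline Z_{\B^+}$. The image of $\xi^\mu$ in $\mathcal W$ is $(\xi^{-w_j}\bigwedge^j\xi^\mu)_j$, which is integral. So $\xi^\mu$ extends to a point $z_0\in\overline Z(\B^+)$. Its reduction maps to $(e_j)_j$, where $e_j$ is the projector onto the lowest weight space of $\bigwedge^jV_{\Cp}$.

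We compute the differential at the identity of the orbit map $J_{\Cp}\to\mathcal W_{\Cp}$ of $(e_j)_j$. It sends $(N,N')$ to $(Ne_j-e_jN')_j$. Decompose $V_{\Cp}$ and $\Lie G_{\Cp}$ by $\mu$-weights. Then
\[ Ne_j-e_jN'=N_{>0}\,e_j+(N_0-N'_0)\,e_j-e_j\,N'_{<0}. \]
The three terms have positive, zero and negative weights, so on the kernel they vanish separately.
\begin{itemize}
\item For $j=\dim V_{\leq k}$, the image of $e_j$ is the line $\det V_{\leq k}$. Hence $N_{>0}$ preserves every $V_{\leq k}$, and so $N_{>0}=0$. Dually, $N'_{<0}=0$.
\item For a weight $k$ and $j=\dim V_{<k}+1$, the image of $e_j$ is $\det V_{<k}\otimes V_k$. By induction on $k$, $N_0-N'_0$ vanishes on every $V_k$.
\end{itemize}
The kernel is therefore $\{N_{>0}=0,\ N'_{<0}=0,\ N_0=N'_0\}$. All such pairs lie in $\Lie J$, so the kernel has dimension $\dim G$. The differential thus has rank $\dim J-\dim G=\dim G^{\der}$.

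Choose a smooth locally closed $\B^+$-subscheme $\Sigma\subseteq J_{\B^+}$ through the identity section whose special fiber has tangent space complementary to this kernel. After shrinking, $\Sigma$ is irreducible and unramified over $\mathcal W_{\B^+}$, hence also over $\overline Z_{\B^+}$. Its generic fiber has dimension $\dim G^{\der}=\dim Z^\circ_\B$, so it dominates $\overline Z_{\B^+}$. An unramified dominant map from an integral scheme to a normal integral scheme is \'etale \cite[18.10.1]{EGA}. It follows that $\overline Z_{\B^+}$ is smooth at the reduction of $z_0$, and that $o$ is smooth at the identity of the special fiber. By translation, $o$ is smooth along the whole special fiber. It is smooth and surjective on the generic fiber, where the action is transitive.

The image of $o$ is thus open in $\overline Z_{\B^+}$ and smooth over $\B^+$. Let $Z\subseteq\overline Z$ be the open subscheme obtained by deleting the points above $\infty$ that are not in this image. It is smooth over $\FF$ by descent. It is quasi-affine and of finite type over $\FF$, which has an ample line bundle, so it is quasi-projective.
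\end{proof}

\subsection{Sections and tangent spaces}
We use the following form of the transitivity theorem of \cite{HoweTransitivity}, whose $v$-local version for reductive groups is in \cite[Proposition VI.2.4]{FS}. If $g\in G(\B_\dR(R))$ lies in $G(\B^+_\dR)\xi^\mu G(\B^+_\dR)$ at every geometric point, then \'etale locally on $\Spa(R,R^+)$ we have $g=g_1\xi^\mu g_2^{-1}$ with $g_1,g_2\in G(\B^+_\dR)$.

\begin{lemma}\label{lemma.sections}
The points of $\M^\tau_{b,[\mu]}$ with values in $\Spa(R,R^+)$ are the sections of $Z$ over $\FF_R$.
\end{lemma}
\begin{proof}
A section of $Z$ over $\FF_R\setminus\infty$ is an isomorphism $\alpha$ with determinant $\tau$. Let $g\in Z(\B_\dR(R))$ be the point that it induces. As $\overline Z$ is affine over $\FF$, the section extends to $\overline Z$ over $\FF_R$ if and only if $g\in\overline Z(\B^+_\dR(R))$. The extension is unique, and it factors through $Z$ if and only if $g\in Z(\B^+_\dR(R))$. So we must show that $g\in Z(\B^+_\dR(R))$ if and only if $g$ lies in the double coset of $\xi^\mu$ at every geometric point.

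Suppose $g\in Z(\B^+_\dR(R))$. At a geometric point, the ring $\B^+_\dR$ is strictly henselian, so $g$ lifts along the smooth surjection $o$. It therefore lies in the double coset.

Conversely, suppose that $g$ lies in the double coset at every geometric point. \'Etale locally, $g=g_1\xi^\mu g_2^{-1}$. Since $\det g=\det\xi^\mu$, we have $(g_1,g_2)\in J(\B^+_\dR)$. Hence $g$ lies in $Z(\B^+_\dR)$ \'etale locally. As $\B^+_\dR$ is a sheaf, $g\in\overline Z(\B^+_\dR(R))$. That $g$ factors through the open subscheme $Z$ can be checked at the maximal ideals of $R$, and each of these is the support of a geometric point of the cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.shtukas}]
The Jacobian criterion \cite[Theorem IV.4.2]{FS}, in the schematic form given in \cite[Theorem 4.2.1]{IW} and \cite[\S1]{Hamann}, says the following. For $Z\to\FF$ smooth and quasi-projective, the sections $s$ such that $s^*T_{Z/\FF}$ has positive slopes at every geometric point form a cohomologically smooth open subfunctor of the functor of sections. By Proposition \ref{prop.model} and Lemma \ref{lemma.sections}, it remains to compute $s^*T_{Z/\FF}$ for the section $s$ attached to a $C'$-point $\alpha$ of $\M^\tau_{b,[\mu]}$.

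Put $\fg^{\der}=\Lie G^{\der}$. Away from $\infty$, the right action of $G^{\der}$ identifies $s^*T_{Z/\FF}$ with $\fg^{\der}\otimes_E\cO$. Over $\B^+_\dR(C')$, the point $s$ is a translate of $z_0$, so its orbit map is smooth. The completion of $s^*T_{Z/\FF}$ at $\infty$ is therefore the image of $\Lie J\otimes_E\B^+_\dR(C')$ under
\[ (N,N')\mapsto\Ad(\alpha^{-1})N-N'. \]
Now $\Lie J$ is the sum of $\fg^{\der}\oplus\fg^{\der}$ and the diagonally embedded center of $\Lie G$, and the center maps to zero. So the image is the lattice
\[ \fg^{\der}\otimes_E\B^+_\dR(C')\;+\;\Ad(\alpha^{-1})\big(\fg^{\der}\otimes_E\B^+_\dR(C')\big). \]
The modification of $\fg^{\der}\otimes_E\cO$ by this lattice is the bundle $\cE^\circ_{\max}$ of \cite[\S2.2]{HoweConjecture}. By \cite[Proposition 2.3.5]{HoweConjecture}, its slopes are non-negative, and zero is a slope if and only if $\alpha$ is very special. Thus the open subfunctor in the Jacobian criterion is the complement of the very special locus.
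\end{proof}

\end{document}
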